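\documentclass[12pt]{article}
\usepackage[reqno]{amsmath}
\usepackage{amssymb, amsthm, enumerate}

\newtheoremstyle{plainsl}{\topsep}{\topsep}{\slshape}{}{\normalfont\bfseries}{.}{ }{}
\swapnumbers
\theoremstyle{plainsl}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\ints{{\mathbb Z}}
\newcommand\re{{\mathbb R}}
\newcommand\fld{{\mathbb F}}
\newcommand\one{{\bf1}}
\newcommand\cQ{{\mathcal Q}}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\tr{tr}

\title{Almost All Graphs Are Determined by\\ Their Generalized Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \textsl{generalized spectrum} of a graph $X$ consists of the spectrum of $X$ and the spectrum of its complement. We prove that almost all graphs are determined up to isomorphism by their generalized spectrum. The proportion of exceptions among the labelled graphs on $n$ vertices is at most
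\[
    \exp(-\gamma n^{1/16})
\]
for some $\gamma>0$. With the same bound, $X$ is determined by its spectrum and the spectrum of any one of its vertex-deleted subgraphs. The proof starts from a sum over the spectral idempotents which, like the average mixing matrix, is rational and has denominators governed by a discriminant. We show that for a random graph there are no denominators at all.
\end{abstract}

\section{Generalized Spectra}

Let $X$ be a graph with characteristic polynomial $\phi(X,x)$ and complement $\overline X$. We say that $X$ is \textsl{determined by its generalized spectrum} if each graph $Y$ with
\[
    \phi(Y,x)=\phi(X,x),\qquad \phi(\overline Y,x)=\phi(\overline X,x)
\]
is isomorphic to $X$.

Haemers has conjectured that almost all graphs are determined by $\phi(X,x)$ alone \cite{vDH,Haemers}, and Koval and Kwan \cite{KK} proved that exponentially many are. The corresponding problem for the generalized spectrum was taken up by Wang and Xu \cite{WX}. Wang \cite{Wang} proved that $X$ is determined by its generalized spectrum if the determinant of its walk matrix, divided by $2^{\lfloor n/2\rfloor}$, is odd and square-free. This is expected to hold for a positive proportion of graphs, although we know of no proof. Wang and Zhao \cite{WZ} showed that almost all graphs have no cospectral mate arising from a rational orthogonal matrix with a fixed denominator. The difficulty is that the denominator can be enormous. We settle the problem for the generalized spectrum.

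By a \textsl{random graph} we mean one chosen uniformly from the graphs on $\{1,\ldots,n\}$. Throughout $n$ is large, and an event is \textsl{negligible} if its probability is at most $\exp(-\gamma n^{1/16})$ for some constant $\gamma>0$.

\begin{theorem}\label{thm:graphs}
Outside a negligible event, a random graph $X$ has the following properties.
\begin{enumerate}[(a)]
    \item It is determined by its generalized spectrum.
    \item If $\phi(Y,x)=\phi(X,x)$ and $\phi(Y\setminus v,x)=\phi(X\setminus u,x)$ for some vertices $v$ of $Y$ and $u$ of $X$, then $Y$ is isomorphic to $X$.
\end{enumerate}
\end{theorem}

The number of isomorphism classes of graphs is asymptotic to $2^{\binom n2}/n!$, and so (a) and (b) also hold for almost all isomorphism classes. We do not prove Haemers's conjecture itself.

Both parts come from one result. Consider pairs $(A,w)$, where $A$ is a symmetric integer matrix and $w$ is an integer vector. Two pairs $(A,w)$ and $(B,z)$ are \textsl{cospectral} if $A$ and $B$ have the same characteristic polynomial and
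\[
    w^T(xI-A)^{-1}w=z^T(xI-B)^{-1}z.
\]

\begin{theorem}\label{thm:main}
Let $A$ be the adjacency matrix of a random graph. Let $w$ be either the all-ones vector $\one$, or a uniformly random $01$-vector independent of $A$. Outside a negligible event, each pair cospectral to $(A,w)$ has the form $(Q^TAQ,Q^Tw)$ for a signed permutation matrix $Q$.
\end{theorem}

Two of our lemmas have parallels in Godsil's treatment of the average mixing matrix $\sum_r E_r\circ E_r$, where the $E_r$ are the spectral idempotents of $A$ \cite{Godsil}. He shows that this matrix is rational because field automorphisms permute its summands. He bounds its denominators in terms of the discriminant, by writing $E_r$ as a polynomial in $A$. Analogous facts hold for a different sum over the idempotents. The first turns a cospectral pair into an eigenvector of $A$ over a finite abelian group. The second confines the large primes involved to a list that is short enough to be checked against the random choice of $w$.

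From Section~3 on, $A$ and $w$ are as in Theorem~\ref{thm:main}, and
\[
    m:=2\lceil n^{1/16}\rceil,\qquad K:=e^{m/400}.
\]

\section{Rationality}

A pair $(A,w)$ is \textsl{controllable} if no real eigenvector of $A$ is orthogonal to $w$. For graphs with $w=\one$, the existence of the matrix in the next lemma is due to Johnson and Newman \cite{JN}, and its rationality to Wang and Xu \cite{WX}. We use the argument from \cite{Godsil}.

\begin{lemma}\label{lem:rat}
Suppose $(A,w)$ is controllable and cospectral to $(B,z)$. If $A=\sum_r\theta_rE_r$ and $B=\sum_r\theta_rF_r$ are the spectral decompositions, then
\[
    Q:=\sum_r\frac{E_rwz^TF_r}{w^TE_rw}
\]
is a rational orthogonal matrix, with $Q^TAQ=B$ and $Q^Tw=z$.
\end{lemma}

\begin{proof}
By controllability, the eigenvalues are simple and $E_rw\ne0$. Comparing residues at $\theta_r$, we find that $w^TE_rw=z^TF_rz$. So the vectors $E_rw$ and the vectors $F_rz$ form two orthogonal bases of eigenvectors with matching lengths, and $Q$ maps $F_rz$ to $E_rw$. This proves everything but rationality. An automorphism of the splitting field that sends $\theta_r$ to $\theta_s$ sends $E_r$ to $E_s$ and $F_r$ to $F_s$. Hence it fixes $Q$.
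\end{proof}

Let $G$ be a finite abelian group and suppose $g\in G^n$. We call $g$ an \textsl{eigenvector of $A$ over $G$} if its entries generate $G$ and there is an endomorphism $T$ of $G$ such that
\[
    \sum_j A_{ij}g_j=Tg_i,\qquad i=1,\ldots,n.
\]
We abbreviate this to $Ag=Tg$. We say $g$ is \textsl{orthogonal to $w$} if $\sum_iw_ig_i=0$.

Characters and forms take their values in $\re/\ints$, and $\|t\|$ is the distance from $t$ to the nearest integer. A \textsl{quadratic form} on an abelian group is a function $\kappa$ such that $\kappa(-x)=\kappa(x)$ and the \textsl{polarization}
\[
    \beta(x,y):=\kappa(x+y)-\kappa(x)-\kappa(y)
\]
is bilinear. Then $\beta(x,x)=2\kappa(x)$, and
\begin{equation}\label{eq:quad}
    \kappa\Bigl(\sum_a x_af_a\Bigr)=\sum_a x_a^2\,\kappa(f_a)+\sum_{a<b}x_ax_b\,\beta(f_a,f_b)
\end{equation}
for group elements $f_a$ and integers $x_a$. We call $g$ \textsl{isotropic} if $\sum_i\kappa(g_i)=0$ for each quadratic form $\kappa$ on $G$.

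If $g$ is an eigenvector then $G$ is a $\ints[x]$-module, with $x$ acting as $T$. The image of an isotropic eigenvector orthogonal to $w$ in a quotient module is again an isotropic eigenvector orthogonal to $w$.

\begin{lemma}\label{lem:group}
Let $Q$ be a rational orthogonal matrix such that $Q^TAQ$ and $Q^Tw$ are integral. If $Q$ is not a signed permutation matrix, then $A$ has an isotropic eigenvector $g$ orthogonal to $w$, over a finite group with a nonzero character $\chi$ such that
\[
    \sum_i\|\chi(g_i)\|^2\le1.
\]
\end{lemma}

\begin{proof}
Set $L=Q\ints^n$ and $G=(\ints^n+L)/L$, and let $g_i$ be the image of $e_i$. Since $L$ is $A$-invariant and contains $w$, we see that $g$ is an eigenvector orthogonal to $w$.

Let $\kappa$ be a quadratic form on $G$. Pull it back to the lattice $\ints^n+L$ and apply \eqref{eq:quad} to a basis. This gives a real symmetric matrix $H$ such that the pullback is $x^THx$ modulo 1. The columns of $Q$ lie in $L$, where the pullback vanishes, and so modulo 1
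\[
    \sum_i\kappa(g_i)=\tr(H)=\tr(Q^THQ)=0.
\]

Finally, some column $q$ of $Q$ is not integral. The map $x\mapsto q^Tx$ takes integer values on $L$, and so induces a nonzero character $\chi$ of $G$. As $q$ is a unit vector, the inequality follows.
\end{proof}

\section{Spread Vectors}

We show that the eigenvectors of a random graph are well distributed, over all abelian groups at once.

Let $g$ be a vector with $n$ entries from an abelian group and let $G$ be the subgroup they generate. If $G$ is infinite we read $1/|G|$ as 0. For a set of indices $C$, let $\mu_C$ be the distribution of $\sum_{i\in C}a_ig_i$, where the $a_i$ are independent and uniform in $\{0,1\}$. Let $\nu_C$ be the distribution of the difference of two independent samples from $\mu_C$. Thus $\nu_C(0)=\|\mu_C\|_2^2$, and the squared $\ell^2$-distance from $\mu_C$ to its translate by $x$ is $2(\nu_C(0)-\nu_C(x))$.

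Enlarging $C$ does not increase $\|\mu_C\|_\infty$. So if $C_1$ and $C_2$ are disjoint subsets of $C$, Cauchy--Schwarz gives
\begin{equation}\label{eq:cs}
    \|\mu_C\|_\infty\le\bigl(\nu_{C_1}(0)\,\nu_{C_2}(0)\bigr)^{1/2}.
\end{equation}

We call $C$ a \textsl{block} if $|C|\le m$ and
\[
    \nu_C(0)\le\max\{1.05/|G|,\ K^{-2}\}.
\]
We say that $g$ is \textsl{spread} if it has $m^6$ pairwise disjoint blocks.

\begin{lemma}\label{lem:spread}
Suppose $g$ is spread.
\begin{enumerate}[(a)]
    \item If $a$ is a uniformly random $01$-vector, then $\sum_ia_ig_i$ takes each value with probability at most $\max\{1.05/|G|,K^{-2}\}$.
    \item If $|G|\le K^2$ and $C$ is a block, then the support of $\mu_C$ contains more than half of $G$, and each nonzero character $\chi$ of $G$ satisfies
    \[
        \sum_{i\in C}\|\chi(g_i)\|^2\ge\frac1{11}.
    \]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply \eqref{eq:cs} to two blocks. In (b) we have $|G|\,\|\mu_C\|_2^2\le1.05$, and so the support has size at least $|G|/1.05$. By Parseval's identity,
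\[
    0.05\ge\prod_{i\in C}\cos^2(\pi\chi(g_i))\ge1-\pi^2\sum_{i\in C}\|\chi(g_i)\|^2.\qedhere
\]
\end{proof}

Define
\[
    P(C):=\{x:\nu_C(x)\ge0.99\,\nu_C(0)\}.
\]
The greedy selection in the next proof is adapted from Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS}.

\begin{lemma}\label{lem:greedy}
If $g$ is not spread, there is a set $C$ of size at most $m^7+m$, with subsets $C_1$ and $C_2$, such that $P:=P(C_1)\cap P(C_2)$ contains $g_j$ for all $j\notin C$ and
\[
    |P|\,\|\mu_C\|_\infty\le0.99.
\]
\end{lemma}

\begin{proof}
Note that $G\ne0$. Let $C_0$ be the union of a maximal family of disjoint blocks. No subset of the complement of $C_0$ is a block.

Start with $C_1=\emptyset$ and, as long as there is an index $j\notin C_0\cup C_1$ with $g_j\notin P(C_1)$, add it to $C_1$. Each step replaces $\nu_{C_1}(0)$ by the mean of $\nu_{C_1}(0)$ and $\nu_{C_1}(g_j)$, and so multiplies it by at most $0.995$. Since $0.995^m\le K^{-2}$, the process stops in fewer than $m$ steps. Construct $C_2$ in the same way from the indices outside $C_0\cup C_1$, and set $C=C_0\cup C_1\cup C_2$. Only the final inequality remains to be proved.

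Write $P_i=P(C_i)$ and $s_i=|P_i|\,\nu_{C_i}(0)$. Since $\nu_{C_i}$ is a probability distribution, $s_i\le1/0.99$. By \eqref{eq:cs},
\[
    |P|\,\|\mu_{C_1\cup C_2}\|_\infty\le\sqrt{s_1s_2}.
\]
If $s_1\le0.95$ we are done, so assume $s_1>0.95$.

Let $H=P_1+P_1$. By the triangle inequality for translates of $\mu_{C_1}$, we have $\nu_{C_1}(x)\ge0.96\,\nu_{C_1}(0)$ for $x$ in $H$. Therefore
\begin{equation}\label{eq:H}
    |H|\le\frac1{0.96\,\nu_{C_1}(0)}<\frac32|P_1|.
\end{equation}
A standard argument of Freiman now shows that $H$ is a subgroup. Indeed $P_1=-P_1$, and if $x=a+b$ with $a,b\in P_1$ then
\[
    |(x+P_1)\cap P_1|=|(a+P_1)\cap(-b+P_1)|\ge2|P_1|-|H|>\tfrac12|P_1|.
\]
So for $x$ and $y$ in $H$ the sets $x+P_1$ and $y+P_1$ meet, whence $x-y\in H$.

As $C_1$ is not a block, \eqref{eq:H} implies that $H\ne G$. If $j\notin C_0\cup C_1$, then $g_j\in P_1\subseteq H$. If $g_j\notin H$ for some $j$ in $C_1$, then $\nu_{C_1}(H)\le1/2$, whereas $\nu_{C_1}(H)\ge0.99s_1>1/2$. Consequently $\mu_{C_1\cup C_2}$ is supported on $H$, and there is an index $j$ in $C_0$ such that $g_j\notin H$. Adding $j$ to $C_1\cup C_2$ halves the largest probability, and so $|P|\,\|\mu_C\|_\infty\le\frac12\sqrt{s_1s_2}<0.99$.
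\end{proof}

\begin{theorem}\label{thm:spread}
With probability at least $1-e^{-n/200}$, the following holds for each abelian group $\Gamma$, each endomorphism $T$ of $\Gamma$ and each $b$ in $\Gamma$. If $g\in\Gamma^n$ and
\begin{equation}\label{eq:rows}
    \sum_jA_{ij}g_j=Tg_i+b,\qquad i=1,\ldots,n,
\end{equation}
then $g$ is spread.
\end{theorem}

\begin{proof}
Consider any quadruple $(\Gamma,T,b,g)$ where $g$ is not spread, and choose $C$, $C_1$ and $C_2$ as in Lemma~\ref{lem:greedy}. The \textsl{type} of the quadruple consists of these three sets, together with the set of all integer relations, with coefficients at most $n$ in absolute value, among the $d=2|C|+1$ elements
\[
    g_t,\quad Tg_t\quad(t\in C),\qquad b.
\]

We count the types. These relations are exactly the vectors from $[-n,n]^d$ in the subgroup of $\ints^d$ that they generate. A maximal independent set of them generates a subgroup of it with index at most $(n\sqrt d)^d\le n^{2d}$, by Hadamard's inequality. Each further relation that enlarges the subgroup at least halves the index, and so $3d\log_2n$ relations suffice to generate. As $d=O(n^{7/16})$, the number of types is
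\[
    \exp(O(d^2\log^2n))=e^{o(n)}.
\]

Fix a type and, without reference to $A$, a quadruple $(\Gamma^*,T^*,b^*,g^*)$ of that type. Let $P^*$ and $\mu_C^*$ be its set and distribution from Lemma~\ref{lem:greedy}. Suppose some quadruple $(\Gamma,T,b,g)$ of the same type satisfies \eqref{eq:rows}. If $j\notin C$ then $g_j$ lies in the support of $\nu_{C_1}$, and so
\[
    g_j=\sum_{t\in C}r_{jt}g_t,\qquad r_{jt}\in\{0,\pm1\}.
\]
Define $h_t=g_t^*$ for $t$ in $C$, and $h_j=\sum_tr_{jt}g_t^*$ for $j\notin C$. The numbers $\nu_{C_i}(0)$ and $\nu_{C_i}(g_j)$ are determined by the relations with coefficients at most 2, and hence $h_j\in P^*$. After substitution, each equation in \eqref{eq:rows} is one of the relations in the type. Hence
\[
    \sum_jA_{ij}h_j=T^*h_i+b^*,\qquad i\notin C.
\]

There are at most $|P^*|^{n-|C|}$ possibilities for $h$. Fix one, and condition on all entries of $A$ except those with exactly one index in $C$. The displayed equations are then independent, and each holds with probability at most $\|\mu_C^*\|_\infty$. So this type contributes probability at most $0.99^{n-|C|}$, and the theorem follows on summing over the types.
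\end{proof}

\section{Discriminants}

The formula used in \cite{Godsil} to bound the denominators of the idempotents makes sense over any field, and it shows that isotropic eigenvectors occur only where the discriminant vanishes. (Discriminants were applied to generalized spectra by Wang and Yu \cite{WY}.)

\begin{lemma}\label{lem:disc}
Let $M$ be a symmetric matrix over a field, with characteristic polynomial $\phi$. If $v$ is an eigenvector with eigenvalue $\theta$ and $v^Tv=0$, then $\theta$ is a repeated root of $\phi$.
\end{lemma}

\begin{proof}
Suppose $\theta$ is a simple root. Set $\ell(x)=\phi(x)/(x-\theta)$ and $E=\ell(M)/\phi'(\theta)$. Then $E$ is symmetric, its columns are multiples of $v$, and $Ev=v$. Hence $E=\alpha vv^T$ for some $\alpha$, and $\alpha\,v^Tv=1$.
\end{proof}

Call an element $\theta$ of a field \textsl{large} if the subring it generates has more than $K$ elements. In characteristic zero all elements are large. The next proof follows a list of primes while the matrix is exposed, an idea we take from Nguyen and Wood \cite{NW}. Its treatment of characteristic zero follows Tao and Vu \cite{TV}. That almost all graphs are controllable is a theorem of O'Rourke and Touri \cite{OT}.

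\begin{theorem}\label{thm:large}
Outside a negligible event:
\begin{enumerate}[(a)]
    \item $(A,w)$ is controllable.
    \item Over no field of odd characteristic does $A$ have an eigenvector $v$ with a large eigenvalue such that $v^Tv=w^Tv=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take a random graph on $n+1$ vertices. Let $M$ be its adjacency matrix if $w$ is random, and its Seidel matrix if $w=\one$. Let $M_t$ be the leading $t\times t$ submatrix, and write
\[
    M_{t+1}=\begin{pmatrix}M_t&c_t\\ c_t^T&0\end{pmatrix}.
\]
Thus $c_t$ is independent of $M_t$, and is uniform in $\{0,1\}^t$ or in $\{\pm1\}^t$.

It suffices to prove (a) and (b) for $(M_n,c_n)$. If $w$ is random, this pair has the same distribution as $(A,w)$. Suppose $w=\one$. An eigenvector of $A$ orthogonal to $\one$, with eigenvalue $\lambda$, is an eigenvector of the Seidel matrix $J-I-2A$ with eigenvalue $-1-2\lambda$, and this is large if $\lambda$ is. If $\Delta$ is the diagonal matrix with diagonal $c_n$, then $\Delta M_n\Delta$ is distributed as $J-I-2A$. Finally the map $v\mapsto\Delta v$ takes its eigenvectors to those of $M_n$, preserves $v^Tv$, and takes $\one$ to $c_n$.

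Fix an algebraic closure of each prime field of characteristic other than two, and let $\theta$ range over their elements. Let $N_t(\theta)$ be the kernel of $M_t-\theta I$. Set $t_0=\lceil n/5\rceil$ and suppose $t_0\le t\le n$. We say that $\theta$ is \textsl{listed at time $t$} if either:
\begin{enumerate}[(i)]
    \item the characteristic is zero and $\theta$ is an eigenvalue of $M_t$; or
    \item the characteristic is odd, $\theta$ is large and is a repeated root of the characteristic polynomial of $M_t$, and the discriminant of this polynomial is a nonzero integer.
\end{enumerate}
In (ii) the characteristic divides the discriminant, whose absolute value is at most $(2n)^{n^2}$. So $O(n^4)$ elements are listed at each time.

For each listed $\theta$ we choose up to three \textsl{test vectors} in $N_t(\theta)$, depending only on $M_t$. One is an arbitrary nonzero vector. In addition, if $N_t(\theta)$ contains at most two lines on which $v^Tv=0$, we choose a nonzero vector on each of them.

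A test vector $v$ satisfies \eqref{eq:rows} for the graph on the first $t$ vertices; in the Seidel case take $T=-(\theta+1)/2$ and $b=\one^Tv/2$. The additive group generated by the entries of $v$ is closed under multiplication by $\theta$, and so has more than $K$ elements. Apply Theorem~\ref{thm:spread} and Lemma~\ref{lem:spread}(a) with $t$ in place of $n$, noting that the value of $m$ for $t$ is at least half its value for $n$. Unless $M_t$ lies in an event of probability $e^{-t/200}$, each test vector is orthogonal to $c_t$ with conditional probability at most $1.05/K$. Hence, outside a negligible event, at no time $t$ is a test vector orthogonal to $c_t$. We assume this from now on.

A vector $(v,s)$ lies in $N_{t+1}(\theta)$ if and only if
\[
    (M_t-\theta I)v+sc_t=0,\qquad c_t^Tv=\theta s.
\]
Taking $s=0$ shows that $\dim N_t(\theta)\ge\dim N_{t+1}(\theta)-1$. If $\theta$ is listed at time $t$, then the inner product of the first equation with a test vector gives $s=0$, and therefore
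\begin{equation}\label{eq:drop}
    \dim N_t(\theta)=\dim N_{t+1}(\theta)+1.
\end{equation}

Suppose the characteristic is zero and $\dim N_t(\theta)\ge2$, where $2t_0\le t\le n$. Then $\theta$ is listed at time $t-1$, and \eqref{eq:drop} applies. Repeating this, we find that $\dim N_{t_0}(\theta)\ge2+t-t_0>t_0$, which is impossible. So $M_t$ has simple eigenvalues, and nonzero discriminant, when $2t_0\le t\le n$. In particular each eigenvector of $M_n$ is a multiple of a test vector, and (a) follows.

Now suppose the characteristic is odd and $\theta$ is large. If $t$ is $n-1$ or $n$ and $\dim N_t(\theta)\ge3$, then $\dim N_{t-1}(\theta)\ge2$ and $\theta$ is listed at time $t-1$. Repeating as before gives $\dim N_{2t_0}(\theta)\ge3+t-2t_0>2t_0$. Hence $N_{n-1}(\theta)$ and $N_n(\theta)$ have dimension at most two.

If $N_n(\theta)$ contains three lines on which $v^Tv=0$, then it has dimension two and $v^Tv$ vanishes on all of it. It contains a nonzero vector with last entry zero, and so Lemma~\ref{lem:disc} shows that $\theta$ is listed at time $n-1$. Then \eqref{eq:drop} gives $\dim N_{n-1}(\theta)=3$, a contradiction. So there are at most two such lines. If there is one, then $\theta$ is listed at time $n$, again by Lemma~\ref{lem:disc}, and each such line is spanned by a test vector. This proves (b).
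\end{proof}

\section{Groups of Moderate Order}

For groups of order at most $K^2$ we can estimate the expected number of eigenvectors directly. The Fourier computation is modelled on Wood's work on sandpile groups \cite{Wood}.

Let $\sigma^+(G)$ and $\sigma^-(G)$ be the numbers of symmetric and skew-symmetric bilinear forms on $G$, and let $G[2]$ be the subgroup of elements $x$ with $2x=0$. Write $G$ as a direct sum of cyclic groups, with generators $f_a$ of order $d_a$. The two kinds of form differ only in the choices for $\beta(f_a,f_a)$, and so
\begin{equation}\label{eq:ratio}
    \frac{\sigma^-(G)}{\sigma^+(G)}=\frac{|G[2]|}{|G|}.
\end{equation}

\begin{lemma}\label{lem:fourier}Suppose the entries of $g$ generate $G$, where $|G|\le K^2$, and $g$ is spread. Then for each $h$ in $G^n$,
\[
    \Pr(Ag=h)\le3\,\sigma^-(G)\,|G|^{-n}.
\]
\end{lemma}

\begin{proof}
Let $\widehat G$ be the character group of $G$. For $\xi$ in $\widehat G^n$, set $z_{ij}=\xi_i(g_j)+\xi_j(g_i)$. By Fourier inversion and the bound $|\cos\pi t|\le\exp(-4\|t\|^2)$,
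\begin{equation}\label{eq:fourier}
    |G|^n\Pr(Ag=h)\le\sum_\xi\exp\Bigl(-4\sum_{i<j}\|z_{ij}\|^2\Bigr).
\end{equation}
Let $C$ be the union of $m$ disjoint blocks, and fix $\xi_i$ for $i$ in $C$. We discard the terms $z_{ij}$ with neither index in $C$. The sum over the remaining $\xi_j$ is then
\[
    \exp\Bigl(-4\sum_{\substack{i<j\\ i,j\in C}}\|z_{ij}\|^2\Bigr)\prod_{j\notin C}S_j,
    \qquad S_j:=\sum_{\xi_j}\exp\Bigl(-4\sum_{i\in C}\|z_{ij}\|^2\Bigr).
\]
By Lemma~\ref{lem:spread}(b), the vectors $(z_{ij})_{i\in C}$ for two different values of $\xi_j$ are at distance at least $\sqrt{m/11}$. So all terms of $S_j$ but one are at most $e^{-m/11}$, and the sum of these terms is at most $K^2e^{-m/11}\le n^{-2}$. In particular $\prod_jS_j\le2$. There are three cases.

First suppose that $\sum_{i\in C}r_ig_i=0$ for some integers $r_i$ with $|r_i|\le2$, while $\chi:=\sum_{i\in C}r_i\xi_i$ is not zero. Then $\sum_{i\in C}r_iz_{ij}=\chi(g_j)$ whatever $\xi_j$ is, and by Cauchy--Schwarz
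\[
    \sum_{i\in C}\|z_{ij}\|^2\ge\frac{\|\chi(g_j)\|^2}{4m^2}.
\]
Hence $S_j\le(1+2n^{-2})\exp(-\|\chi(g_j)\|^2/m^2)$. There are $m^6-m$ disjoint blocks outside $C$, and so
\[
    \prod_{j\notin C}S_j\le2\exp\Bigl(-\frac{m^6-m}{11m^2}\Bigr).
\]
There are at most $|G|^{m^2}\le\exp(m^3/200)$ choices for $(\xi_i)_{i\in C}$, and so this case contributes $o(1)$ to \eqref{eq:fourier}.

Otherwise, every relation among the $g_i$ $(i\in C)$ with coefficients at most 2 in absolute value holds for the $\xi_i$. Two subsets that each contain more than half of $G$ have sum $G$, and so by Lemma~\ref{lem:spread}(b) each element of $G$ is a $01$-combination of the $g_i$ with $i$ in $C$. It follows that $g_i\mapsto\xi_i$ extends to a homomorphism from $G$ to $\widehat G$. Thus there is a bilinear form $\beta$ such that $\xi_i=\beta(g_i,\cdot)$ for $i$ in $C$. The second case, where $\beta$ is skew-symmetric, contributes at most $2\sigma^-(G)$.

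In the third case the form $\beta'(x,y):=\beta(x,y)+\beta(y,x)$ is not zero, and $z_{ij}=\beta'(g_i,g_j)$ for $i$ and $j$ in $C$. Divide the blocks of $C$ into two sets of $m/2$. The entries in a block generate $G$, and so each block in the first set contains an index $i$ with $\beta'(g_i,\cdot)\ne0$. Applying Lemma~\ref{lem:spread}(b) to these characters and the blocks in the second set, we get
\[
    \sum_{\substack{i<j\\ i,j\in C}}\|z_{ij}\|^2\ge\frac{m^2}{44}.
\]
The number of bilinear forms is at most $|G|^{\log_2|G|}\le\exp(m^2/20000)$, and so this case also contributes $o(1)$.
\end{proof}

Next we count isotropic vectors. Each symmetric bilinear form $\beta$ is the polarization of a quadratic form. To see this, use \eqref{eq:quad} with $\kappa(f_a)$ a half of $\beta(f_a,f_a)$, chosen to have order dividing $d_a$ when $d_a$ is odd. The quadratic forms with zero polarization are the characters $\chi$ with $2\chi=0$. Hence the group $\cQ_0$ of quadratic forms, and the group $\cQ_1$ generated by $\cQ_0$ and the characters, have orders
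\[
    |\cQ_0|=|G[2]|\,\sigma^+(G),\qquad |\cQ_1|=|G|\,\sigma^+(G).
\]

For $\kappa$ in $\cQ_1$, let $\tau(\kappa)$ be the mean of $\exp(2\pi i\kappa(x))$ over $G$, and let $R$ be the radical of the polarization of $\kappa$. The restriction of $\kappa$ to $R$ is a character, and on expanding $|\tau(\kappa)|^2$ we find that
\begin{equation}\label{eq:gauss}
    |\tau(\kappa)|^2=\begin{cases}|R|/|G|,&\text{if $\kappa$ vanishes on $R$;}\\ 0,&\text{otherwise.}\end{cases}
\end{equation}
If $\cQ$ is $\cQ_0$ or $\cQ_1$, the proportion of vectors $g$ in $G^n$ such that $\sum_i\kappa(g_i)=0$ for all $\kappa$ in $\cQ$ is
\begin{equation}\label{eq:prop}
    \frac1{|\cQ|}\sum_{\kappa\in\cQ}\tau(\kappa)^n.
\end{equation}

\begin{theorem}\label{thm:moderate}
Outside a negligible event, $A$ has no spread isotropic eigenvector orthogonal to $w$ over a group $G$ with $K<|G|\le K^2$.
\end{theorem}

\begin{proof}
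Fix $G$. By \eqref{eq:gauss} we have $|\tau(\kappa)|^2\le1/2$ when $\kappa\ne0$. As $|\cQ|\le\exp(O(m^2))$, the proportion \eqref{eq:prop} is at most $2/|\cQ|$. If $w=\one$, an isotropic vector orthogonal to $w$ satisfies the conditions for $\cQ_1$. If $w$ is random, we use $\cQ_0$ together with Lemma~\ref{lem:spread}(a). In either case, the expected number of spread isotropic generating vectors orthogonal to $w$ is at most
\[
    \frac{3\,|G|^n}{|G|\,\sigma^+(G)}.
\]
Apply Lemma~\ref{lem:fourier} with $h=Tg$, for each $T$ in $\End(G)$. If there is one eigenvector of the kind in question, its images under $\Aut(G)$ provide $|\Aut(G)|$ of them. So by \eqref{eq:ratio}, the probability that there is one is at most
\[
    9\,\frac{|\End(G)|}{|\Aut(G)|}\,\frac{|G[2]|}{|G|^2}.
\]

Modulo its Jacobson radical, $\End(G)$ is a product of $s$ matrix algebras over prime fields, where $s$ is the number of distinct elementary divisors of $G$. More than a quarter of the elements of each algebra are invertible, and $s!\le|G|$. Thus $|\End(G)|/|\Aut(G)|\le4^s=|G|^{o(1)}$. The number of abelian groups of order $D$ is $D^{o(1)}$. If $D_2$ is the largest power of two dividing $D$, the total probability is therefore at most
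\[
    \sum_{D>K}D_2D^{-7/4}\le K^{-1/4}\sum_{D\ge1}D_2D^{-3/2}=O(K^{-1/4}).\qedhere
\]
\end{proof}

\section{Characteristic Two}

Theorem~\ref{thm:large} says nothing about fields of characteristic two. Here we use the fact that quadratic forms on $\ints_2^r$ may take values of order four; congruences modulo four play a similar role in \cite{Wang}.

\begin{lemma}\label{lem:two}
The probability that $A$ has an isotropic eigenvector over $\ints_2^r$ is at most $104\cdot2^{-r}$.
\end{lemma}

\begin{proof}
Let $G=\ints_2^r$. If the entries of $g$ generate $G$, then its coordinate vectors span a subspace $V$ of $\fld_2^n$ with dimension $r$. Half the product of two coordinate functions is a quadratic form on $G$. So if $g$ is isotropic then $V\subseteq V^\perp$, and we may assume $r\le n/2$.

Modulo 2, the matrix $A$ is a uniformly random alternating matrix. The kernel of the linear map $A\mapsto Ag$ consists of the alternating forms whose radical contains $V$, and has dimension $\binom{n-r}2$. Hence, for each $h$,
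\[
    \Pr(Ag=h)\le2^{\binom{n-r}2-\binom n2}=2^{r(r+1)/2}\,|G|^{-n}.
\]

There are at most $4\cdot2^{k(r-k)}$ subgroups $R$ of index $2^k$ in $G$. For each, there are at most $2^{k(k+1)/2}$ symmetric forms with radical $R$, and each of these is the polarization of at most $2^k$ quadratic forms that vanish on $R$. So by \eqref{eq:gauss}, and since $r\le n/2$,
\[
    \sum_{\kappa\in\cQ_0}|\tau(\kappa)|^n
    \le4\sum_{k=0}^r2^{k(r-k)+k(k+1)/2+k-kn/2}
    \le4\sum_{k\ge0}2^{(3k-k^2)/2}<26.
\]
As $|\cQ_0|=2^{r+r(r+1)/2}$, we conclude from \eqref{eq:prop} that the expected number of isotropic eigenvectors over $G$ is at most $26\cdot2^{-r}|\End(G)|$. We divide by $|\Aut(G)|$ as before, noting that $|\End(G)|\le4|\Aut(G)|$.
\end{proof}

\section{Cospectral Pairs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Outside a negligible event, the conclusions of Theorems~\ref{thm:spread}, \ref{thm:large} and~\ref{thm:moderate} hold and, by Lemma~\ref{lem:two}, there is no isotropic eigenvector over $\ints_2^r$ with $2^r>K$. In particular each eigenvector of $A$ over a finite group is spread.

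Let $(B,z)$ be cospectral to $(A,w)$. Since $(A,w)$ is controllable, Lemma~\ref{lem:rat} provides a rational orthogonal matrix $Q$ with $B=Q^TAQ$ and $z=Q^Tw$. Suppose $Q$ is not a signed permutation matrix, and take $G$, $g$ and $\chi$ from Lemma~\ref{lem:group}. We view $G$ as a $\ints[x]$-module.

Suppose $G$ has a composition factor of order greater than $K$. This is a finite field $\fld$, the quotient of $\ints[x]$ by a maximal ideal. A finite module over a commutative ring is the direct sum of its primary components, and so $\fld$ is also a quotient of $G$. The image $v$ of $g$ in $\fld^n$ is an isotropic eigenvector orthogonal to $w$, and its eigenvalue generates $\fld$. We have excluded this in characteristic two. If $\psi$ is an additive character of $\fld$ then $y\mapsto\psi(y^2)$ is a quadratic form, and therefore $v^Tv=0$. So Theorem~\ref{thm:large}(b) excludes it in odd characteristic.

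Thus each composition factor has order at most $K$. If $|G|>K^2$, a composition series then yields a quotient whose order is greater than $K$ and at most $K^2$, contrary to Theorem~\ref{thm:moderate}. Hence $|G|\le K^2$, and Lemma~\ref{lem:spread}(b) gives
\[
    1\ge\sum_i\|\chi(g_i)\|^2\ge\frac{m^6}{11}.
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
If two adjacency matrices are conjugate under a signed permutation matrix then, on taking absolute values of the entries, we see that the graphs are isomorphic.

If $A$ is the adjacency matrix of $X$, then
\[
    (-1)^n\phi(\overline X,-x-1)=\det(xI-A+J)=\phi(X,x)\bigl(1+\one^T(xI-A)^{-1}\one\bigr).
\]
So graphs with the same generalized spectrum give cospectral pairs with $w=z=\one$, and (a) follows from Theorem~\ref{thm:main}.

For (b), fix $u$. Let $A$ be the adjacency matrix of $X\setminus u$ and let $w$ be the characteristic vector of the neighbourhood of $u$. Define $(B,z)$ in the same way from $Y$ and $v$. Since
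\[
    \phi(X,x)=\phi(X\setminus u,x)\bigl(x-w^T(xI-A)^{-1}w\bigr),
\]
the two pairs are cospectral. Theorem~\ref{thm:main}, with $n-1$ in place of $n$, shows that outside a negligible event the adjacency matrices of $X$ and $Y$ are conjugate under a signed permutation matrix. We finish by summing over the $n$ choices for $u$.
\end{proof}

A generalized spectrum is a pair of ordinary spectra, and so we have the following.

\begin{corollary}\label{cor:count}
The number of distinct characteristic polynomials of graphs on $n$ vertices is at least
\[
    (1-o(1))\,\frac{2^{n(n-1)/4}}{\sqrt{n!}}.
\]
\end{corollary}

\section{Questions}

Three problems remain that seem close to this work.

\begin{enumerate}
    \item
    Is the proportion of graphs that are not determined by their generalized spectrum exponentially small in $n$? The switching construction counted by Haemers and Spence \cite{HS} shows that it can be no smaller than this.
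    \item
    Is it true for almost all graphs that each rational orthogonal matrix $Q$ with $Q^TAQ$ integral is a signed permutation matrix? Without the vector $w$ we have nothing against which to test the primes that divide the discriminant.
    \item
    Can the exponent $n(n-1)/4$ in Corollary~\ref{cor:count} be raised to $(1-o(1))n^2/2$, as Haemers's conjecture would imply?
\end{enumerate}

\end{document}
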